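\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\Lip}{\operatorname{Lip}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{Hall's ray inside self-similar Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every sufficiently large real number is the Lagrange constant of a point of the middle-third Cantor set. The same holds for every self-similar subset of the line with more than one point. For orientation-preserving systems with the open set condition, we also find the exact Hausdorff dimension of the set of points with a given large Lagrange constant.
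\end{abstract}

\section{Introduction}

The Lagrange spectrum of a set of real numbers records how well its elements are approximated by fractions $p/q$ at the scale $q^{-2}$. More precisely, the \emph{Lagrange constant} of an irrational number $x$ and the \emph{Lagrange spectrum} of a set $E\subset\R$ are
\[
k(x)=\limsup_{q\to\infty}\frac{1}{q\operatorname{dist}(qx,\Z)}
\qquad\text{and}\qquad
L(E)=\{k(x)\colon x\in E\setminus\Q,\ k(x)<\infty\}.
\]

The set $L(\R)$ is the classical Lagrange spectrum (see \cite{CF}). It is discrete below $3$, and Hall \cite{Ha} proved that it contains a half-line, now called \emph{Hall's ray}. The size of the sets of numbers that produce these values is measured by
\[
D(t)=\dim\{x\in\R\setminus\Q\colon k(x)\le t\},
\]
where $\dim$ denotes Hausdorff dimension. Moreira \cite{Mo} showed that $D$ is continuous. Moreira and Villamil \cite{MV} showed that the level set $k^{-1}(t)$ already has dimension $D(t)$ when $t$ is interior to the spectrum.

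Large spectra have since been found in other settings. Moreira and Roma\~na \cite{MR} treated surface horseshoes, and Bezerra, Moreira and Vieira \cite{BMV} treated typical diffeomorphisms in any dimension. For simultaneous approximation there are the recent results of Kleinbock \cite{Kl} and of Cheung, Wang and Zhang \cite{CWZ}. In all of these works the point may be chosen freely in the phase space of the dynamics that defines the spectrum.

This freedom is lost in a problem of Mahler \cite{Ma}, who asked how well the irrational points of the middle-third Cantor set can be approximated by rationals. For the natural measure on this set, almost every point has $k(x)=\infty$ \cite{EFS,SW}, and B\'enard, He and Zhang \cite{BHZ} proved the full analogue of Khintchine's theorem. Bugeaud \cite{Bu} constructed points of the set with any irrationality exponent, and with a prescribed order of approximation up to a constant factor. The points with $k(x)<\infty$ form a subset of full dimension, by Kleinbock and Weiss \cite{KW} and Kristensen, Thorn and Velani \cite{KTV}. These results do not control the value of the constant. They leave open the following case of Mahler's problem:

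\begin{center}
\it Can the Lagrange constant of a point of the Cantor set be prescribed exactly? Does Hall's ray survive inside this set?
\end{center}

The answer is positive, for every self-similar set.

\begin{ltheorem}\label{thm:ray}
Let $C\subset\R$ be a self-similar set with more than one point. Then $L(C)\supset[t_0,\infty)$ for some $t_0$.
\end{ltheorem}

We know of no earlier proof that the spectrum of the middle-third set even has positive Lebesgue measure. Self-similarity cannot be weakened to self-conformality: the numbers with partial quotients in $\{1,2\}$ form a regular Cantor set with bounded spectrum.

We can also say how many points realize each value. Call a self-similar set \emph{standard} if it has more than one point and is generated by orientation-preserving similarities satisfying the open set condition. The middle-third set is standard. We let $\PGL_2(\R)$ act on $\R\cup\{\infty\}$ by M\"obius maps.

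\begin{ltheorem}\label{thm:level}
Let $C$ be a standard self-similar set. There is $t_0$ such that, for every $t\ge t_0$ and every $g\in\PGL_2(\R)$,
\[
\dim\{x\in g(C)\colon k(x)=t\}=\dim\{x\in g(C)\colon k(x)\le t\}=\dim C+D(t)-1.
\]
\end{ltheorem}

Together with Hensley's asymptotic formula \cite{He}, this shows that the points of the middle-third set with Lagrange constant exactly $t$ form a set of dimension
\[
\frac{\log2}{\log3}-\frac{6}{\pi^2t}+O\Big(\frac{\log t}{t^2}\Big).
\]
Letting $t\to\infty$ recovers the full dimension theorem of \cite{KW,KTV} for this set.

Theorem \ref{thm:level} says that codimensions add, as they would for independent sets. For sets invariant under multiplication by two multiplicatively independent integers, the corresponding upper bound was conjectured by Furstenberg and proved by Shmerkin \cite{Sh} and Wu \cite{Wu}. For a set defined by continued fractions and a self-similar set, more is known about sums than about intersections. The sum has the expected dimension \cite{HS}. When the dimensions add up to more than one, Algom, Rodriguez Hertz and Wang \cite{ARW} proved that the convolution of the natural measures is absolutely continuous. This gives information on the intersection for a set of translations of positive measure, but not for a given one. Our last result holds in every relative position. Let $T(x)=1/x \bmod 1$ be the Gauss map. Gauss--Cantor sets are recalled in Section \ref{sec:pre}.

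\begin{ltheorem}\label{thm:slice}
Let $C$ be a standard self-similar set. There is $\eta>0$ such that the following holds for every $g\in\PGL_2(\R)$.
\begin{enumerate}
\item If $F\subset(0,1)\setminus\Q$ is compact and $T(F)\subset F$, then
\[
\dim(g(C)\cap F)\le\dim C+\max\{\dim F,\,1-\eta\}-1.
\]
\item If $K$ is a Gauss--Cantor set with $\dim K>1-\eta$, then the points of $g(C)$ that are $\PGL_2(\Z)$-equivalent to a point of $K$ form a set of dimension $\dim C+\dim K-1$.
\end{enumerate}
\end{ltheorem}

The proof starts from the symbolic mechanism of Bezerra, Moreira and Vieira \cite[Section 3]{BMV}, which has its origin in \cite{MR}. One takes a block on which the observable peaks and glues it into a subshift on which the observable is lower. Repeating this with longer and longer contexts turns the height of the peak into a Lagrange value. In our problem a single sequence built in this way has no reason to define a point of $C$. We therefore leave long stretches of the sequence undetermined between consecutive peaks. This gives a Cantor set of dimension close to one on which $k$ is constant, and the task is to show that it meets $C$.

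To do so, we integrate smooth approximations of a measure on this Cantor set against the natural measure of $C$. Limits of this kind are used for random fractals by Shmerkin and Suomala \cite{SS}. The increments are exponentially small on average over relative positions, by the Fourier argument that goes back to Kaufman \cite{Ka}. The effective equidistribution theorem of \cite{BHZ} converts this average into a bound at each position, and its power saving absorbs the small codimension of the Cantor set. A power saving plays a similar role in the work of Yu \cite{Yu} and of He and Liao \cite{HL} on very well approximable points in fractals.

Section \ref{sec:pre} fixes the notation and states the results that we quote. Section \ref{sec:symbolic} contains the gluing construction. Section \ref{sec:intersection} estimates the intersection of $C$ with Cantor sets defined by blocks of partial quotients. Theorems \ref{thm:ray}, \ref{thm:level} and \ref{thm:slice} are proved in Section \ref{sec:proofs}.

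\section{Preliminaries}\label{sec:pre}

We write $A\lesssim B$ when $A$ is at most a constant times $B$. Throughout, $G=\PSL_2(\R)$ and $\Gamma=\PSL_2(\Z)$.

\subsection{Continued fractions}

A \emph{word} is a finite sequence of positive integers, called its \emph{digits}. A word is \emph{even} if its length is even. Put $\gamma_a(x)=1/(a+x)$. For $v=(a_1,\dots,a_n)$, let $q_n$ be the denominator of $[0;a_1,\dots,a_n]$ and set
\[
\gamma_v=\gamma_{a_1}\circ\dots\circ\gamma_{a_n},\qquad I_v=\gamma_v([0,1]),\qquad \ell_v=q_n^{-2},\qquad\theta_v=q_{n-1}/q_n\in[0,1].
\]
The empty word has $\ell_v=1$ and $\theta_v=0$. If $v$ is even, then $\gamma_v\in\Gamma$. The interval $J=[-1/4,3/2]$ satisfies $\gamma_v(J)\subset J$, and $|\gamma_v'(x)|=\ell_v(1+\theta_vx)^{-2}$. We use the elementary estimates
\begin{equation}\label{eq:cf}
\tfrac14\ell_u\ell_v\le\ell_{uv}\le\ell_u\ell_v,\qquad
\tfrac12\ell_v\le|I_v|\le\ell_v\le2^{1-n},\qquad
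\tfrac17\ell_v\le|\gamma_v'|\le2\ell_v\ \text{ on }J,
\end{equation}
and the identity
\begin{equation}\label{eq:ratio}
\frac{|I_{va}|}{|I_v|}=\frac{1+\theta_v}{(a+\theta_v)(a+1+\theta_v)}.
\end{equation}
A set of words is \emph{prefix-free} if none of its elements is a prefix of another. The intervals $I_v$ of such a set have disjoint interiors.

A finite set $B$ of non-empty words defines the \emph{Gauss--Cantor set}
\[
K(B)=\{[0;v_1v_2v_3\dots]\colon v_i\in B\}.
\]
Reversing a word does not change $\ell_v$, so reversing all words of $B$ does not change $\dim K(B)$. We write $F_N=K(\{1,\dots,N\})$, and recall that $\dim F_N<1$ and $\dim F_N\to1$.

If $F\subset(0,1)\setminus\Q$ is compact and $T(F)\subset F$, then $F\subset F_N$ for some $N$. Moreover, the box dimension of $F$ equals $\dim F$, by bounded distortion and \cite[Theorem 3.1]{Fa}.

\subsection{Lagrange constants}

The \emph{height} of a bi-infinite sequence of digits at the position $i$ is
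\[
\lambda_i=[a_i;a_{i+1},a_{i+2},\dots]+[0;a_{i-1},a_{i-2},\dots].
\]
For $x=[a_0;a_1,\dots]$ we use the same formula, stopping the second term at $a_1$. By \eqref{eq:cf}, changing or deleting the digits at distance more than $p$ from $i$ changes $\lambda_i$ by at most $2^{2-p}$. Perron's formula states that $k(x)=\limsup_i\lambda_i$. The function $k$ is invariant under $\PGL_2(\Z)$. Since $a_i<\lambda_i<a_i+2$, we have $\dim F_{\lfloor t\rfloor-2}\le D(t)\le\dim F_{\lfloor t\rfloor}$ for large $t$. In particular $D(t)\to1$.

\begin{theorem}[Hall \cite{Ha}]\label{thm:hall}
$F_4+F_4=[\sqrt2-1,\,4(\sqrt2-1)]$. This interval has length greater than one.
\end{theorem}

We call a finite set of words $B$ \emph{$t$-admissible} if every bi-infinite concatenation of its words has all heights at most $t$.

\begin{theorem}[Moreira, {\cite[Theorem 1 and Lemma 2]{Mo}}]\label{thm:moreira}
The function $D$ is continuous. If $t>3$ and $s<D(t)$, there is a $t$-admissible set $B$ with $\dim K(B)>s$.
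\end{theorem}

\subsection{Self-similar sets}

Until the proof of Theorem \ref{thm:ray}, $C$ is a standard self-similar set of dimension $\delta>0$. It is generated by finitely many maps $\varphi_i(x)=r_ix+\tau_i$ with $0<r_i<1$. For a string of indices $w=i_1\dots i_k$, put $|w|=k$, $\varphi_w=\varphi_{i_1}\circ\dots\circ\varphi_{i_k}$ and $r_w=r_{i_1}\cdots r_{i_k}$. Let $r_{\min}=\min r_i$.

The probability measure $\sigma=\sum_ir_i^\delta(\varphi_i)_*\sigma$ is Ahlfors regular \cite{Hu}:
\begin{equation}\label{eq:regular}
r^\delta\lesssim\sigma([x-r,x+r])\lesssim r^\delta\qquad(x\in C,\ 0<r\le1).
\end{equation}
A standard consequence of the upper bound, obtained by testing $\sigma\times\sigma$ against a Fej\'er kernel, is
\begin{equation}\label{eq:fourier}
\int_{-H}^H|\widehat\sigma(\xi)|^2\,d\xi\lesssim H^{1-\delta}\qquad(H\ge1).
\end{equation}
For $0<r\le1$, let $W(r)$ be the set of strings $w$ with $r_w\le r$ whose proper prefixes all have ratio larger than $r$. Then $r_{\min}r\le r_w\le r$ for $w\in W(r)$, and
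\[
\sigma=\sum_{w\in W(r)}r_w^\delta(\varphi_w)_*\sigma.
\]

\subsection{Configurations}

A \emph{configuration} is an element of $G$ with no pole in $J$. The configurations form an open set $\cG\subset G$, with coordinates
\[
g_{\alpha,\beta,\theta}(x)=\alpha+\frac{\beta x}{1+\theta x},\qquad\alpha\in\R,\quad\beta>0,\quad-\tfrac23<\theta<4.
\]
Haar measure has a smooth density in these coordinates. The sets
\[
\cG_M=\{g\in\cG\colon M^{-1}\le g'\le M\text{ and }|g|\le M\text{ on }J\}
\]
are compact and exhaust $\cG$.

Let $f$ be a smooth function supported in $J$ and let $g\in\cG$. We write $g_*f$ for the density of the image of $f\,dx$ under $g$, and we put
\[
\langle g,f\rangle=\int g_*f\,d\sigma.
\]
Since $(g_*f)\circ\varphi_w=r_w^{-1}(\varphi_w^{-1}g)_*f$, for every even word $y$ we have the renormalization formula
\begin{equation}\label{eq:renorm}
\langle g\gamma_y,f\rangle=\sum_{w\in W(\ell_y)}r_w^{\delta-1}\langle\varphi_w^{-1}g\gamma_y,f\rangle.
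\end{equation}

\begin{proposition}\label{prop:compact}
For every $M$ there is $M'$ with the following property. If $g\in\cG_M$, then the sum \eqref{eq:renorm} has at most $M'$ non-zero terms, and each of them has $\varphi_w^{-1}g\gamma_y\in\cG_{M'}$.
\end{proposition}

\begin{proof}
By \eqref{eq:cf}, the derivative of $h=\varphi_w^{-1}g\gamma_y$ on $J$ lies between $1/(7M)$ and $2M/r_{\min}$. If the term is non-zero, then $h(J)$ meets $C$, so $h$ is bounded on $J$. In that case $\varphi_w(C)$ meets $g\gamma_y(J)$. All these pieces $\varphi_w(C)$ lie in one interval of length $\lesssim\ell_y$, and each contributes mass $r_w^\delta\gtrsim\ell_y^\delta$ to it. Now \eqref{eq:regular} bounds their number.
\end{proof}

\subsection{Effective equidistribution}

Give $X=G/\Gamma$ its invariant probability measure $m_X$ and the distance induced by a right-invariant Riemannian metric on $G$. The norm $\|\cdot\|_{\Lip}$ is the supremum norm plus the Lipschitz constant.

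\begin{theorem}[B\'enard--He--Zhang, {\cite[Theorem C]{BHZ}}]\label{thm:bhz}
There is $c_0>0$ such that, for every bounded Lipschitz function $\Phi$ on $X$, every $x\in X$ and every $k\ge0$,
\[
\sum_{|w|=k}r_w^\delta\,\Phi(\varphi_w^{-1}x)=\int\Phi\,dm_X+O\big(\|\Phi\|_{\Lip}\,e^{-c_0k}\big).
\]
The implied constant is uniform for $x$ in a compact set.
\end{theorem}

This is their theorem for the random walk with law $\sum_ir_i^\delta\,\mathrm{Dirac}(\varphi_i^{-1})$. The maps $\varphi_i^{-1}$ are expanding affine maps with no common fixed point in $\R$, as that theorem requires. It is stated there for smooth test functions, and the Lipschitz case follows by smoothing.

\section{Lagrange constants of concatenations}\label{sec:symbolic}

In this section we adapt the gluing construction of \cite[Section 3]{BMV}. Our subshift has heights that may come arbitrarily close to the peak, so the gluing words must be chosen with some care. The device of passing between two admissible continuations is familiar from the study of $L(\R)$, see for example \cite{MV}.

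\begin{proposition}\label{prop:exit}
Let $B$ be $t$-admissible with $\dim K(B)>\log2/\log3$. There are words $U$ and $U'$ with the following properties.
\begin{enumerate}
\item If $\omega$ is a left-infinite concatenation of words of $B$ and $\xi$ is any right-infinite sequence, then $\omega U\xi$ has height at most $t$ at every position of $\omega U$.
\item If $\omega$ is a right-infinite concatenation of words of $B$ and $\xi$ is any left-infinite sequence, then $\xi U'\omega$ has height at most $t$ at every position of $U'\omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a word \emph{initial} if it begins the expansion of a point of $K(B)$. We claim that there are initial words $ua$ and $ua''$ with $a''\ge a+2$.

Otherwise, the digits that can follow an initial word $v$ lie among two consecutive integers. By \eqref{eq:ratio}, the corresponding subintervals fill a proportion at most $2/(3+\theta_v)\le2/3$ of $I_v$. For $s=\log2/\log3$, concavity gives $\sum_a|I_{va}|^s\le2\cdot3^{-s}|I_v|^s=|I_v|^s$. Hence $\dim K(B)\le s$, a contradiction.

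Let $U$ be the word $u$ followed by the digit $a+1$. Extend $\omega ua$ and $\omega ua''$ to bi-infinite concatenations of words of $B$. At a position of $\omega u$, the height is a monotone function of the complete quotient that follows $u$. For $\omega U\xi$ this quotient lies in $(a+1,a+2)$, hence between the quotients of the two concatenations. So the height is at most $t$.

At the last position of $U$, let $\zeta$ be the contribution of the digits to the left. The height there is less than $a+2+\zeta\le a''+\zeta$. This is less than the height of the second concatenation at the same position, hence less than $t$.

This proves item 1. Item 2 is item 1 for the reversed words.
\end{proof}

\begin{proposition}\label{prop:peak}
Let $t\ge6$ and let $B$ be as in Proposition \ref{prop:exit}. There are even words $X_j$, of length $2j+O(1)$ and with uniformly bounded digits, with the following property. If $Z_j$, $j\ge j_0$, are concatenations of words of $B$ whose lengths tend to infinity, then
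\[
k\big([0;Z_{j_0}X_{j_0}Z_{j_0+1}X_{j_0+1}\dots]\big)=t.
\]
\end{proposition}

\begin{proof}
By Theorem \ref{thm:hall} we can write
\[
t=d+[0;b_1,b_2,\dots]+[0;b'_1,b'_2,\dots],
\]
with $d$ a positive integer and $b_i,b_i'\in\{1,2,3,4\}$. Put
\[
X_j=U\,(b_j,\dots,b_1,\,d,\,b'_1,\dots,b'_{j'})\,U',
\]
where $j'\in\{j,j+1\}$ is chosen to make $X_j$ even.

The height at the central digit $d$ of $X_j$ tends to $t$. The heights at the digits $b_i$ and $b_i'$ are less than $6$. Apart from finitely many, the remaining positions lie in the words $U'Z_jU$.

Take a position in $U'$ or in the first half of $Z_j$. Replace everything to the right of $Z_j$ by an infinite concatenation of words of $B$, and extend the sequence arbitrarily to the left. These changes are made at a distance that tends to infinity with $j$, so they change the height by $o(1)$. By item 2 of Proposition \ref{prop:exit}, the original height is at most $t+o(1)$. Item 1 gives the same bound in the second half of $Z_j$ and in $U$. Perron's formula completes the proof.
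\end{proof}

\section{Intersections with the self-similar set}\label{sec:intersection}

We fix the constants
\begin{equation}\label{eq:constants}
c_1=\frac{c_0}{\log(1/r_{\min})},\qquad
\kappa=\min\Big\{\frac12,\frac{c_1}{32}\Big\},\qquad
\eta=\min\Big\{\frac{\delta\kappa}{32},\frac{c_1}{16}\Big\}.
\end{equation}
They depend only on the maps $\varphi_i$, and $\eta\le\delta/64$.

\subsection{Choice of the blocks}

Let $R\ge(\log4)/\eta$. An \emph{$R$-alphabet} is a non-empty, finite, prefix-free set $\cB$ of even words $z$ with $e^{-3R}\le\ell_z\le e^{-R}$. Its \emph{defect} is
\[
\df(\cB)=-\frac1R\log\Big(\#\cB\cdot\min_{z\in\cB}\ell_z\Big)\le3.
\]
The defect plays the role of a codimension.

\begin{proposition}\label{prop:blocks}
Let $0<s<1$. In each of the following cases, for every large $R$, there is an $R$-alphabet $\cB$ with $\df(\cB)\le1-s+O(1/R)$ and with the stated property.
\begin{enumerate}
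\item If $F$ is as in Theorem \ref{thm:slice} and $\dim F<s$, then $F\subset K(\cB)$ and $\#\cB\le2e^{sR}$.
\item If $\dim K(B)>s$, then every word of $\cB$ is a concatenation of words of $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
For item 1, choose $N$ with $F\subset F_N$ and $\dim F_N>s$. For each point of $F_N$, take the shortest even prefix $z$ of its expansion with $\ell_z\le e^{-R}$. These words form a prefix-free set, and $\ell_z\gtrsim e^{-R}$. Their intervals cover $F_N$, so there are at least $e^{sR}$ of them when $R$ is large. At most $e^{sR}$ of the intervals meet $F$, because $F$ has box dimension less than $s$. Let $\cB$ consist of $\lceil e^{sR}\rceil$ of these words, including all those whose intervals meet $F$. Since $T(F)\subset F$, we get $F\subset K(\cB)$.

For item 2, concatenate words of $B$ in all possible ways, stopping as soon as $\ell_z\le e^{-R}$. The resulting intervals cover $K(B)$, so we obtain at least $e^{sR}$ distinct words when $R$ is large. If some of them have odd length, then $B$ contains a word of odd length, and we append it to each of those. This leaves at least $e^{sR}/2$ distinct even words with $e^{-R}\lesssim\ell_z\le e^{-R}$. By \eqref{eq:cf}, each of them has a bounded number of prefixes in this collection. Let $\cB$ be the set of those that are not proper prefixes of others. Then $\#\cB\gtrsim e^{sR}$.
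\end{proof}

For the rest of this section, $\cB_1,\cB_2,\dots$ is a sequence of $R$-alphabets. We put
\[
\Lambda=\{[0;z_1z_2\dots]\colon z_j\in\cB_j\}
\qquad\text{and}\qquad
\pi(n)=\#\{j\le n\colon\df(\cB_j)>\eta\}.
\]
Let $\cY_n$ be the set of concatenations $z_1\dots z_n$ with $z_j\in\cB_j$. It is prefix-free. Put $P_n=1/\#\cY_n$. By \eqref{eq:cf} and the inequality $4\le e^{\eta R}$, every $y\in\cY_n$ satisfies
\begin{equation}\label{eq:weights}
e^{-4Rn}\le\ell_y\le e^{-Rn}
\qquad\text{and}\qquad
P_n/\ell_y\le e^{2\eta Rn+3R\pi(n)}.
\end{equation}

Fix a smooth function $\psi\ge0$ with integral one, supported in $J$ and positive in the interior of $J$. Define the probability densities
\[
\Psi_n=P_n\sum_{y\in\cY_n}(\gamma_y)_*\psi,\qquad\Psi_0=\psi.
\]
A superscript $(m)$ refers to the shifted sequence $\cB_{m+1},\cB_{m+2},\dots$. Thus
\begin{equation}\label{eq:split}
\Psi_{m+L}=P_m\sum_{y\in\cY_m}(\gamma_y)_*\Psi^{(m)}_L.
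\end{equation}
In the next two subsections, implied constants may depend on $R$ and on a compact set of configurations. They do not depend on the sequence of alphabets.

\subsection{An average over configurations}

\begin{proposition}\label{prop:average}
Let $\Delta=\Psi_{L+1}^{(m)}-\Psi_L^{(m)}$ and let $\Omega\subset\cG$ be compact. Then
\[
\|\Delta\|_{C^1}\lesssim e^{8RL}
\qquad\text{and}\qquad
\int_\Omega|\langle h,\Delta\rangle|\,dh\lesssim e^{2R\pi(m+L+1)-\delta RL/8}.
\]
\end{proposition}

\begin{proof}
Write $\pi=\pi(m+L+1)$. We have $\|(\gamma_z)_*\psi\|_{C^1}\lesssim\ell_z^{-2}$, so the first estimate follows from \eqref{eq:weights}.

Among the words $z\in\cY_L^{(m)}$ with $\ell_z$ in one dyadic range, the intervals $\gamma_z(J)$ have bounded overlap, because the intervals $I_z$ have disjoint interiors. There are $\lesssim L+1$ such ranges. The same holds with $L+1$ in place of $L$, so \eqref{eq:weights} gives
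\[
\|\Delta\|_\infty\lesssim(L+1)e^{2\eta RL+3R\pi}.
\]

Fix $\theta$ in a compact subinterval of $(-2/3,4)$ and put $f=(g_{0,1,\theta})_*\Delta$. Since $\|f\|_1\le2$, we get
\begin{equation}\label{eq:L2}
\|f\|_2^2\lesssim(L+1)e^{2\eta RL+3R\pi}.
\end{equation}
By \eqref{eq:split}, $\Delta$ is the average over $z\in\cY_L^{(m)}$ of the functions $(\gamma_z)_*(\Psi_1^{(m+L)}-\psi)$. Each of them has integral zero, $L^1$ norm at most $2$, and support of diameter $\lesssim e^{-RL}$. These properties persist under $g_{0,1,\theta}$. Hence
\begin{equation}\label{eq:low}
|\widehat f(\xi)|\lesssim|\xi|\,e^{-RL}.
\end{equation}

Now $\langle g_{\alpha,\beta,\theta},\Delta\rangle=\int\beta^{-1}f((x-\alpha)/\beta)\,d\sigma(x)$. We apply Plancherel's theorem in $\alpha$. Then we integrate $\beta$ over a compact subinterval of $(0,\infty)$ and use \eqref{eq:fourier}. This gives
\begin{align*}
\iint|\langle g_{\alpha,\beta,\theta},\Delta\rangle|^2\,d\alpha\,d\beta
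&=\int|\widehat f(\xi)|^2\int|\widehat\sigma(\xi/\beta)|^2\,\frac{d\beta}\beta\,d\xi\\
&\lesssim\int|\widehat f(\xi)|^2(1+|\xi|)^{-\delta}\,d\xi.
\end{align*}
By \eqref{eq:low}, the range $|\xi|\le e^{RL/2}$ contributes $\lesssim e^{-RL/2}$. The remaining range contributes at most $e^{-\delta RL/2}\|f\|_2^2$. By \eqref{eq:L2} and $2\eta\le\delta/32$, the total is $\lesssim e^{3R\pi-\delta RL/4}$. Integrating in $\theta$ and applying the Cauchy--Schwarz inequality gives the second estimate.
\end{proof}

\subsection{Convergence at every configuration}

The next proposition is the main estimate of the paper. It replaces the average in Proposition \ref{prop:average} by a pointwise bound.

\begin{proposition}\label{prop:main}
For every $M$, uniformly in $g\in\cG_M$ and $n\ge0$,
\[
|\langle g,\Psi_{n+1}-\Psi_n\rangle|\lesssim e^{5R\pi(n+1)-\eta Rn}.
\]
\end{proposition}

\begin{proof}
Put $L=\lfloor\kappa n\rfloor$, $m=n-L\ge n/2$ and $\pi=\pi(n+1)$. Let $\Delta=\Psi_{L+1}^{(m)}-\Psi_L^{(m)}$. By \eqref{eq:split} and \eqref{eq:renorm},
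\begin{equation}\label{eq:expand}
\langle g,\Psi_{n+1}-\Psi_n\rangle
=\sum_{y\in\cY_m}\ \sum_{w\in W(\ell_y)}P_m\,r_w^{\delta-1}\,\langle\varphi_w^{-1}g\gamma_y,\Delta\rangle.
\end{equation}
The function $\Delta$ is the same for all $y$ and $w$. This allows us to bound the terms by a single function on $X$.

Let $M'$ be given by Proposition \ref{prop:compact}. Choose a Lipschitz function $\chi\colon G\to[0,1]$ with compact support in $\cG$ and equal to one on $\cG_{M'}$. Define
\[\Phi(h\Gamma)=\sum_{\gamma\in\Gamma}\chi(h\gamma)\,|\langle h\gamma,\Delta\rangle|.
\]
The number of non-zero terms is uniformly bounded. On the support of $\chi$, the function $h\mapsto\langle h,\Delta\rangle$ has Lipschitz norm $\lesssim\|\Delta\|_{C^1}$. Proposition \ref{prop:average} and unfolding therefore give
\begin{equation}\label{eq:Phi}
\|\Phi\|_{\Lip}\lesssim e^{8RL}
\qquad\text{and}\qquad
\int\Phi\,dm_X\lesssim e^{2R\pi-\delta RL/8}.
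\end{equation}

We make three observations about \eqref{eq:expand}. First, $r_w\ge r_{\min}\ell_y$, so \eqref{eq:weights} gives
\[
P_mr_w^{\delta-1}\lesssim e^{2\eta Rm+3R\pi}\,r_w^\delta.
\]
Second, $r_{\min}e^{-4Rm}\le r_w\le e^{-Rm}$. Hence the length $k=|w|$ takes $\lesssim m+1$ values, and each of them satisfies $c_0k\ge c_1Rm$. Third, different words $y$ give different elements $\gamma_y\in\Gamma$. So, for fixed $w$, the sum of $|\langle\varphi_w^{-1}g\gamma_y,\Delta\rangle|$ over the words $y$ that occur with $w$ is at most $\Phi(\varphi_w^{-1}g\Gamma)$.

Since $\Phi\ge0$, we may enlarge the sum to all strings $w$ of each of these lengths. Theorem \ref{thm:bhz} at the point $g\Gamma$ and \eqref{eq:Phi} then yield
\begin{align*}
|\langle g,\Psi_{n+1}-\Psi_n\rangle|
&\lesssim e^{2\eta Rm+3R\pi}\sum_k\sum_{|w|=k}r_w^\delta\,\Phi(\varphi_w^{-1}g\Gamma)\\
&\lesssim(m+1)\,e^{2\eta Rm+3R\pi}\big(e^{2R\pi-\delta RL/8}+e^{8RL-c_1Rm}\big).
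\end{align*}
By \eqref{eq:constants}, we have $\delta L/8\ge4\eta n-1$ and $8L-c_1m\le-c_1n/4\le-4\eta n$. The last expression is thus $\lesssim(n+1)e^{5R\pi-2\eta Rn}$, which proves the proposition.
\end{proof}

\subsection{Bounds for the dimension of the intersection}

\begin{proposition}\label{prop:upper}
Let $\cB$ be an $R$-alphabet with $\df(\cB)\le\eta$ and $\#\cB\le2e^{sR}$, where $s\ge1-\eta$. Then, for every $g\in\cG$,
\[
\dim\big(C\cap g(K(\cB))\big)\le\delta+s-1+\frac{\log2}R.
\]
\end{proposition}

\begin{proof}
Take $\cB_j=\cB$ for all $j$. Then $\pi\equiv0$, so $\langle g,\Psi_n\rangle$ is bounded in $n$ by Proposition \ref{prop:main}.

Suppose that $y\in\cY_n$ and that $g(I_y)$ contains a point $x\in C$. Since $\psi$ is positive on a neighbourhood of $[0,1]$, we have $(g\gamma_y)_*\psi\gtrsim\ell_y^{-1}$ on an interval centred at $x$ of length $\gtrsim\ell_y$. By \eqref{eq:regular}, $\langle g\gamma_y,\psi\rangle\gtrsim\ell_y^{\delta-1}$. Also $P_n\ge(2e^{sR})^{-n}\ge\ell_y^{\,s+(\log2)/R}$. Summing over these words $y$, we obtain
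\[
\sum_y\ell_y^{\,\delta+s-1+(\log2)/R}\lesssim\langle g,\Psi_n\rangle\lesssim1.
\]
The intervals $g(I_y)$ cover the intersection and have length $\lesssim\ell_y\le e^{-Rn}$. The bound follows.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $0\le\varepsilon\le\eta$, and suppose that $\df(\cB_j)\le\varepsilon$ for all $j$ outside a set of density zero. Then, for every $g\in G$, there is $\gamma\in\Gamma$ such that
\[
\dim\big(g(C)\cap\gamma(\Lambda)\big)\ge\delta-\varepsilon-\frac{\log4}R.
\]
\end{proposition}

\begin{proof}
Here $\pi(n)=o(n)$. By Proposition \ref{prop:main}, applied to the shifted sequences, the limits
\[
\rho_m(h)=\lim_{n\to\infty}\langle h,\Psi_n^{(m)}\rangle
\]
exist, uniformly on compact subsets of $\cG$. They are continuous and non-negative. Moreover, for every $M$,
\begin{equation}\label{eq:sup}
\sup_{\cG_M}\rho_m\lesssim1+\sum_{n\ge0}e^{5R\pi(m+n+1)-\eta Rn}\le e^{o(m)}\qquad(m\to\infty).
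\end{equation}

We first choose a configuration. By Fubini's theorem, $\int\langle g_{\alpha,1,0},\Psi_n\rangle\,d\alpha=1$, and the integrand vanishes outside a bounded interval independent of $n$. Hence $\int\rho_0(g_{\alpha,1,0})\,d\alpha=1$, and the open set $\{\rho_0>0\}$ is not empty. By Theorem \ref{thm:bhz}, the points $\varphi_w^{-1}g^{-1}\Gamma$ are dense in $X$. So there are a string $w_0$ and $\gamma\in\Gamma$ such that
\[
h=\varphi_{w_0}^{-1}g^{-1}\gamma\in\cG\qquad\text{and}\qquad\rho_0(h)>0.
\]
The map $g\varphi_{w_0}$ sends $C\cap h(\Lambda)$ into $g(C)\cap\gamma(\Lambda)$. It is therefore enough to bound the dimension of $C\cap h(\Lambda)$.

For $y\in\cY_m$, put $\nu(y)=P_m\,\rho_m(h\gamma_y)$. By \eqref{eq:split}, $\nu(y)=\sum_{z\in\cB_{m+1}}\nu(yz)$. These numbers define a measure $\nu$ on $\Lambda$ of total mass $\rho_0(h)>0$, which gives mass $\nu(y)$ to $I_y$. If $\nu(y)>0$, then $h\gamma_y(J)$ meets $C$. Since $C$ is closed, $h_*\nu$ is supported in $C\cap h(\Lambda)$.

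Passing to the limit in \eqref{eq:renorm}, and using Proposition \ref{prop:compact} and \eqref{eq:sup}, we get
\[
\rho_m(h\gamma_y)\le\ell_y^{\delta-1}e^{o(m)}.
\]
The hypothesis on the defects and \eqref{eq:cf} give $P_m/\ell_y\le4^me^{\varepsilon Rm+o(m)}$. Since $\ell_y\le e^{-Rm}$, for every $s<\delta-\varepsilon-(\log4)/R$ we conclude that
\[
\nu(y)\lesssim\ell_y^{\,s}\qquad\text{for all }y\in\textstyle\bigcup_m\cY_m.
\]

Given a small $r>0$, consider the minimal words of $\bigcup_m\cY_m$ with $\ell_y\le r$. Their intervals cover $\Lambda$, have disjoint interiors, and have length $\gtrsim r$. An interval of length $r$ meets a bounded number of them, so it has $\nu$-measure $\lesssim r^s$. The mass distribution principle finishes the proof.
\end{proof}

\section{Proof of the results}\label{sec:proofs}

The number $\eta$ is the one defined in \eqref{eq:constants}. The map $x\mapsto-x$ belongs to $\PGL_2(\Z)$. So, in item 2 of Theorem \ref{thm:slice} and in Theorem \ref{thm:level}, we may assume that $g\in G$.

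\subsection*{Proof of Theorem \ref{thm:slice}}

For item 1, take $s$ with $\max\{\dim F,1-\eta\}<s<1$. For large $R$, Proposition \ref{prop:blocks} gives an $R$-alphabet $\cB$ with $F\subset K(\cB)$, $\#\cB\le2e^{sR}$ and $\df(\cB)\le\eta$.

Let $x\in g(C)\cap F$. The point $x$ is not the pole of $g^{-1}$. If $u$ is a long enough prefix of its expansion, of the appropriate parity, then $g^{-1}\gamma_u\in\cG$. Since $T(F)\subset F$, we have $x\in\gamma_u(K(\cB))$. Thus $g^{-1}(g(C)\cap F)$ is covered by countably many sets $C\cap h(K(\cB))$ with $h\in\cG$. By Proposition \ref{prop:upper}, its dimension is at most $\delta+s-1+(\log2)/R$. Let $R\to\infty$, and then let $s$ decrease to $\max\{\dim F,1-\eta\}$.

For item 2, write $K=K(B)$. Let $F$ be the union of the sets $\gamma_u(K)$ over all suffixes $u$ of words of $B$, including the empty one. Then $F$ is compact, $T(F)\subset F$ and $\dim F=\dim K$. The upper bound follows from item 1, applied to $\gamma g$ for every $\gamma\in\PGL_2(\Z)$.

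For the lower bound, take $1-\eta<s<\dim K$. Let $\cB$ be given by item 2 of Proposition \ref{prop:blocks}, and put $\cB_j=\cB$ for all $j$. Then $\Lambda\subset K$. Proposition \ref{prop:lower} gives the lower bound $\delta+s-1-O(1/R)$. Let $R\to\infty$ and $s\to\dim K$. \qed

\subsection*{Proof of Theorem \ref{thm:level}}

Put $s_0=\max\{1-\eta,\,\log2/\log3\}$. Choose $t_0\ge6$ with $D(t_0)>s_0$, and let $t\ge t_0$.

We begin with the upper bound. Fix $\varepsilon>0$ and an integer $p$ with $2^{2-p}<\varepsilon/2$. Let $F$ be the set of points $[0;a_1,a_2,\dots]\in F_{\lfloor t\rfloor+1}$ such that
\[
[a_i;a_{i+1},\dots]+[0;a_{i-1},\dots,a_{i-p}]\le t+\varepsilon\qquad\text{for all }i>p.
\]
This set is compact and $T(F)\subset F$. We have $k\le t+2\varepsilon$ on $F$, so $\dim F\le D(t+2\varepsilon)$. Every $x$ with $k(x)\le t$ has a tail in $F$, and is therefore $\PGL_2(\Z)$-equivalent to a point of $F$. Item 1 of Theorem \ref{thm:slice} gives
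\[
\dim\{x\in g(C)\colon k(x)\le t\}\le\delta+D(t+2\varepsilon)-1.
\]
By Theorem \ref{thm:moreira}, the right-hand side tends to $\delta+D(t)-1$ as $\varepsilon\to0$.

We now prove the lower bound for the level set. Take $s_0<s<D(t)$. Theorem \ref{thm:moreira} gives a $t$-admissible set $B$ with $\dim K(B)>s$. Let $X_j$ be the words of Proposition \ref{prop:peak}. For large $R$, item 2 of Proposition \ref{prop:blocks} gives an $R$-alphabet $\cB$ made of concatenations of words of $B$, with $\df(\cB)\le1-s+O(1/R)\le\eta$.

Choose $j_0$ so that $\ell_{X_j}\le e^{-R}$ for $j\ge j_0$. We cut $X_j$ into pieces by repeatedly removing the shortest even prefix $z$ with $\ell_z\le e^{-R}$. When no such prefix is left, we attach the remainder to the last piece. The digits of the words $X_j$ are uniformly bounded. So, if $R$ is large, this produces $O(j)$ even words with $e^{-3R}\le\ell_z\le e^{-R}$. We regard each of them as an $R$-alphabet with one element.

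Form the sequence $\cB_1,\cB_2,\dots$ as follows. For $j=j_0,j_0+1,\dots$ in turn, list $j^2$ copies of $\cB$, followed by the one-element alphabets that spell $X_j$. The one-element alphabets occupy a set of indices of density zero. Every point of $\Lambda$ has the form considered in Proposition \ref{prop:peak}. Hence $k=t$ on $\Lambda$, and also on $\gamma(\Lambda)$ for every $\gamma\in\Gamma$. Proposition \ref{prop:lower} gives
\[
\dim\{x\in g(C)\colon k(x)=t\}\ge\delta+s-1-O(1/R).
\]
Let $R\to\infty$ and $s\to D(t)$. \qed

\subsection*{Proof of Theorem \ref{thm:ray}}

Now let $C$ be any self-similar set with more than one point. Two of its generating maps have different fixed points. Sufficiently high even powers of these two maps preserve orientation and send the convex hull of $C$ to disjoint subintervals. They generate a standard self-similar set $C'\subset C$. By Theorem \ref{thm:level}, for all large $t$ the set $\{x\in C'\colon k(x)=t\}$ has dimension $\dim C'+D(t)-1>0$. In particular it is not empty. \qed

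\begin{remark}
The numbers $\eta$ and $t_0$ depend on the rate in Theorem \ref{thm:bhz}, and we have not made them explicit. It is natural to expect item 2 of Theorem \ref{thm:slice} to hold whenever $\dim C+\dim K>1$. Our argument does not reach this range, and it says nothing about the bottom of $L(C)$. For the middle-third set, deciding whether $\sqrt5\in L(C)$ means deciding whether $C$ contains a number equivalent to the golden ratio. This is a case of Mahler's other question in \cite{Ma}, on algebraic irrationals in the Cantor set.
\end{remark}

\end{document}
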